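\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand\eps{\varepsilon}
\newcommand\R{{\mathbf{R}}}
\newcommand\C{{\mathbf{C}}}
\newcommand\Z{{\mathbf{Z}}}
\newcommand\EE{{\mathcal{E}}}
\newcommand\MM{{\mathcal{M}}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Var{\operatorname{Var}}

\theoremstyle{plain}
  \newtheorem{theorem}[subsection]{Theorem}
  \newtheorem{conjecture}[subsection]{Conjecture}
  \newtheorem{proposition}[subsection]{Proposition}
  \newtheorem{lemma}[subsection]{Lemma}
  \newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
  \newtheorem{remark}[subsection]{Remark}
\theoremstyle{definition}
  \newtheorem{definition}[subsection]{Definition}

\begin{document}
\title[Non-scattering Schr\"odinger maps]{Non-scattering Schr\"odinger maps below the harmonic map threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
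The threshold conjecture for the energy-critical Schr\"odinger map equation $u_t=u\times\Delta u$, $u:\R\times\R^2\to S^2$, predicts global existence and scattering for energies below $4\pi$, and in its strong form for degree zero maps of energy below $8\pi$. We show that the scattering assertion is false in both forms. Let $M(Q)\approx 11.70<4\pi$ be the ground state mass of the cubic NLS on $\R^2$. At every energy strictly between $M(Q)$ and $8\pi$ we construct degree zero solitary waves with Schwartz profiles. They form an orbitally stable set which is compact modulo translations, and no nearby solution scatters. The main step is a Palais--Smale condition modulo symmetries for maps of minimal energy with a prescribed scale-invariant momentum. We also obtain solitary waves of arbitrarily small amplitude, including for some targets without harmonic spheres. The global existence assertion of the conjecture is not decided here.
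\end{abstract}

\maketitle

\section{Introduction}

\subsection{The energy-critical Schr\"odinger map equation}

This paper concerns the equation
\begin{equation}\label{sm}
u_t=u\times\Delta u
\end{equation}
for maps $u:I\times\R^2\to S^2\subset\R^3$, where $I$ is a time interval. Put $e_3:=(0,0,1)$. By a \emph{solution} we mean a map obeying \eqref{sm} such that $u-e_3\in C(I;H^k(\R^2))$ for every $k$. Each $S^2$-valued datum in $e_3+H^\infty$ generates a unique maximal-lifespan solution; see \cite{ssb}, \cite{mcg}. The \emph{energy}
$$
E(u):=E_1(u)+E_2(u),\qquad E_j(u):=\frac12\int_{\R^2}|\partial_ju|^2\,dx,
$$
is conserved, and is invariant under the scaling $u(t,x)\mapsto u(t/\lambda^2,x/\lambda)$. The same is true of the integer
$$
\deg u:=\frac1{4\pi}\int_{\R^2}q(u)\,dx,\qquad q(u):=u\cdot(\partial_1u\times\partial_2u).
$$
Since $|q(u)|\le\frac12|\nabla u|^2$, we have
\begin{equation}\label{bog}
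E(u)\ge4\pi|\deg u|.
\end{equation}
The static solutions are the harmonic maps. A smooth harmonic map of finite energy extends to the Riemann sphere \cite{su}, and is then holomorphic or antiholomorphic, so that equality holds in \eqref{bog}. Thus the least energy of a non-constant harmonic map is $4\pi$.

Scattering for \eqref{sm} can be expressed by the finiteness of
$$
S(u):=\int_I\int_{\R^2}|\nabla u|^4\,dx\,dt,
$$
or by asking that the components of $\nabla u$ in a suitable orthonormal frame approach free Schr\"odinger waves in $L^2$. We shall disprove a property which is weaker than both and involves no frame.

\begin{definition}[Dispersion]
A solution \emph{disperses forward in time} if $\sup I=+\infty$ and
$$
\liminf_{t\to+\infty}\ \sup_{x_0\in\R^2}\int_{|x-x_0|\le1}|\nabla u(t,x)|^2\,dx=0.
$$
Dispersion backward in time is defined in the same way.
\end{definition}

A global solution with $S(u)<\infty$ disperses, by H\"older's inequality. One that scatters in some frame also disperses, because the mass of a free wave in unit discs tends to zero uniformly.

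Bejenaru, Ionescu, Kenig, and Tataru \cite{bikt} proved global existence and spacetime bounds for small energy. The expected picture for large data is the following; see \cite{bikt2} and Tataru's lectures in \cite{ktv}.

\begin{conjecture}[Threshold conjecture]\label{conj}
Every maximal-lifespan solution with $E(u)<4\pi$ is global and scatters. In the strong form, the same holds whenever $\deg u=0$ and $E(u)<8\pi$.
\end{conjecture}

\begin{remark}
For equivariant maps of energy below $4\pi$ this was proved in \cite{bikt2}; radial maps were treated by Gustafson and Koo \cite{gk}. Without symmetry, Smith \cite{smith} and Dodson and Smith \cite{ds} obtained regularity criteria which reduce global existence below $4\pi$ to control of $S(u)$. Maps of degree one with energy just above $4\pi$ can blow up \cite{mrr}, \cite{perelman}. The analogous threshold statements are true for wave maps \cite{st1}, \cite{st2}, for the mass-critical NLS \cite{dodson}, and, by the recent work \cite{suzhao}, for the three-dimensional energy-critical NLS.
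\end{remark}

\subsection{Mass and momentum}

Our argument uses two further conservation laws. Let $X$ be the set of $S^2$-valued maps in $e_3+H^1(\R^2;\R^3)$, with the $H^1$ distance, and let $X_0$ consist of those of degree zero. The \emph{mass} of $u\in X$ is
$$
N(u):=\int_{\R^2}(1-u_3)\,dx=\frac12\|u-e_3\|_{2}^2 .
$$
The \emph{momentum} of $u\in X_0$ in the $x_1$ direction is
\begin{equation}\label{Pdef}
P(u):=\int_\R A_u(y)\,dy,\qquad A_u(y):=\int_{x_2>y}q(u)\,dx .
\end{equation}
Formally $P(u)=\int x_2\,q(u)\,dx$, which is the expression of Papanicolaou and Tomaras \cite{pt}. We check in Section \ref{mom-sec} that $A_u$ is integrable and that $N$ and $P$ are conserved.

Translations preserve $E$, $N$, and $P$, and the reflection $x_1\mapsto-x_1$ changes only the sign of $P$. Dilation by $\lambda$ multiplies $N$ by $\lambda^2$ and $P$ by $\lambda$. Hence, for non-constant $u\in X_0$, the ratio
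$$
K(u):=P(u)^2/N(u)
$$
is a second conserved quantity at the critical scaling. For a free wave the corresponding ratio is at most the energy, by the Cauchy--Schwarz inequality. This suggests the following obstruction.

\begin{proposition}[Obstruction to dispersion]\label{obs}
A non-constant solution of degree zero with $E(u)<\min(K(u),8\pi)$ disperses in neither time direction.
\end{proposition}

\subsection{Main result}

Let $Q$ be the positive radial Schwartz solution of $\Delta Q+Q^3=Q$ on $\R^2$, and put $M(Q):=\|Q\|_2^2$. Weinstein \cite{weinstein} proved the sharp inequality
$$
\|f\|_4^4\le\frac{2}{M(Q)}\|f\|_2^2\,\|\nabla f\|_2^2 .
$$
For $f=e^{-|x|^2/2}$ one has $\|f\|_4^4=\pi/2$ and $\|f\|_2^2=\|\nabla f\|_2^2=\pi$. This $f$ is not an optimizer, since $\Delta f$ is not a linear combination of $f$ and $f^3$. Therefore
\begin{equation}\label{gap}
M(Q)<4\pi .
\end{equation}
Numerically, $M(Q)\approx11.70$ and $4\pi\approx12.57$.

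Write $R_\theta$ for the rotation of $\R^3$ by the angle $\theta$ about $e_3$.

\begin{theorem}[Solitary waves below the threshold]\label{main}
Let $M(Q)<E_0<8\pi$. There is $\kappa>E_0$ such that
$$
\MM:=\{U\in X_0:\ E(U)=E_0,\ N(U)=1,\ P(U)=\sqrt\kappa\}
$$
has the following properties.
\begin{itemize}
\item[(i)] (Compactness) $\MM$ is non-empty, and is compact in $X$ modulo translations.
\item[(ii)] (Solitary waves) If $U\in\MM$, then $U-e_3$ is a Schwartz function, and for some $c>0$ and $\omega>c^2/4$ the map
\begin{equation}\label{wave}
u(t,x)=R_{\omega t}\,U(x_1-ct,x_2)
\end{equation}
is a global solution of \eqref{sm}.
\item[(iii)] (Stability) For each $\eps>0$ there is $\delta>0$ such that a solution with $\dist(u(0),\MM)<\delta$ obeys $\dist(u(t),\MM)<\eps$ throughout its lifespan.
\item[(iv)] (Failure of scattering) No solution with $u(0)$ sufficiently close to $\MM$ in $X$ disperses in either time direction.
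\end{itemize}
\end{theorem}

In view of \eqref{gap}, this gives

\begin{corollary}
Both forms of Conjecture \ref{conj} are false. At each energy in $(M(Q),8\pi)$ there is a global solution of degree zero, with $u(0)-e_3$ Schwartz, which does not scatter and has $S(u)=\infty$.
\end{corollary}

\begin{remark}
The proof follows the scheme used by Tao, Visan, and Zhang \cite{tvz} for the mass-critical NLS. They take a sequence of increasingly bad solutions of asymptotically minimal size, use minimality to prevent it from splitting, and obtain compactness modulo symmetries. The same compactness statement is then applied to time slices of solutions. In \cite{tvz} badness is measured by the scattering size, which requires a large data perturbation theory at critical regularity. We measure it by $K$, as Proposition \ref{obs} permits. Because $K$ is conserved, no perturbation theory for \eqref{sm} is needed. Strict subadditivity, and its use to prove stability, go back to Lions \cite{lions} and Cazenave and Lions \cite{cl}. The difficulty specific to our problem is that $P$ is built from the Jacobian $q(u)$, which is not weakly continuous on $X$.
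\end{remark}

\begin{remark}
The closest earlier work is in the physics literature. Cooper \cite{cooper} found numerically a branch of solitary waves of the isotropic planar ferromagnet, which passes from a droplet of spin waves to a skyrmion--antiskyrmion pair as the momentum grows. The prediction of such waves, and the idea of seeking them at fixed mass and momentum, are his. We know of no earlier proof of their existence, or of an application to Conjecture \ref{conj}. Travelling waves for the different equation with easy-plane anisotropy were constructed by Lin and Wei \cite{lw}. The constant $M(Q)$ enters because the envelope of a rapidly oscillating spin wave is governed by the focusing cubic NLS. A similar embedding of the mass-critical NLS into the generalized KdV equation appears in \cite{tao}.
\end{remark}

\begin{remark}
We do not construct finite time blowup, and it remains possible that all solutions in Conjecture \ref{conj} are global. However, this cannot be proved by bounding $S(u)$ in terms of the energy alone. We also do not prove scattering below $M(Q)$, although $M(Q)$ is now the natural candidate for the scattering threshold.
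\end{remark}

\section{The key convergence result}\label{key-sec}

For $\kappa>0$ define the minimal energy
$$
\EE(\kappa):=\inf\{E(u):\ u\in X_0 \text{ non-constant},\ K(u)\ge\kappa\},
$$
and set $\EE(0):=0$. A map attaining the infimum will be called a \emph{minimizer} for $\kappa$. We call $\kappa>0$ \emph{admissible} if
$$
\EE(\kappa)<\min(\kappa,8\pi).
$$

\begin{lemma}[The minimal energy]\label{efn}
The function $\EE$ is finite, continuous, and non-decreasing on $(0,\infty)$. Moreover:
\begin{itemize}
\item[(a)] $\EE(\kappa)<\kappa$ whenever $\kappa>M(Q)$;
\item[(b)] $\lim_{\kappa\to\infty}\EE(\kappa)\ge8\pi$;
\item[(c)] if $\kappa$ is admissible and $0<\kappa'<\kappa$, then $\EE(\kappa')>\frac{\kappa'}{\kappa}\EE(\kappa)$.
\end{itemize}
\end{lemma}

\begin{proposition}[Palais--Smale condition modulo translations]\label{ps}
Let $\kappa$ be admissible, and let $u_n\in X_0$ satisfy
$$
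N(u_n)\to1,\qquad \liminf_{n\to\infty}P(u_n)\ge\sqrt\kappa,\qquad E(u_n)\to\EE(\kappa).
$$
Then, along a subsequence, suitable translates of $u_n$ converge in $X$ to a minimizer $U$ with $N(U)=1$ and $P(U)=\sqrt\kappa$.
\end{proposition}

\begin{proposition}[Minimizers are solitary waves]\label{el}
Let $\kappa$ be admissible and let $U$ be a minimizer for $\kappa$. Then $K(U)=\kappa$. If $U$ is normalized so that $N(U)=1$ and $P(U)>0$, then it has the properties in Theorem \ref{main}(ii).
\end{proposition}

These three statements are proved in Sections \ref{cc-sec}--\ref{ps-sec}, and Proposition \ref{obs} in Section \ref{mom-sec}. We first deduce the main theorem from them. We also use the continuity of $P$ on $\{u\in X_0:E(u)<8\pi\}$, which is contained in Lemma \ref{weak}.

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{efn} we have $\EE(E_0)<E_0$, while $\EE(\kappa)>E_0$ for large $\kappa$. So there is $\kappa>E_0$ with $\EE(\kappa)=E_0$. This $\kappa$ is admissible, and the elements of $\MM$ are minimizers for it.

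After dilating and reflecting, a minimizing sequence has $N=1$ and $P\ge\sqrt\kappa$. Proposition \ref{ps} then produces an element of $\MM$. Applying the proposition to sequences in $\MM$ completes the proof of (i). Part (ii) is Proposition \ref{el}.

By (i) and continuity, if $\dist(v_n,\MM)\to0$, then $\deg v_n=0$ for large $n$ and
\begin{equation}\label{near}
\big(E(v_n),N(v_n),P(v_n)\big)\to(E_0,1,\sqrt\kappa).
\end{equation}
As $E_0<\min(\kappa,8\pi)$, Proposition \ref{obs} gives (iv).

If (iii) failed, there would be solutions $u_n$ and times $t_n$ with $\dist(u_n(0),\MM)\to0$ and $\dist(u_n(t_n),\MM)\ge\eps$. By \eqref{near} and the conservation laws, Proposition \ref{ps} applies to $u_n(t_n)$. Since $\MM$ is translation invariant, this is a contradiction.
\end{proof}

\section{The momentum}\label{mom-sec}

Let $\Pi(v):=v/|v|$, and let $X_c$ be the set of smooth maps $\R^2\to S^2$ which equal $e_3$ outside a compact set. This set is dense in $X$: one mollifies and applies $\Pi$, as in \cite{schoen}, and then cuts off at infinity, where the mollified map tends uniformly to $e_3$. The map $q:X\to L^1$ is continuous, so the degree is an integer and is locally constant on $X$.

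The function $A_u$ in \eqref{Pdef} makes sense for every $u\in X$. It is absolutely continuous, and
\begin{equation}\label{var}
\Var(A_u)\le E(u),\qquad A_u(+\infty)=0,\qquad A_u(-\infty)=4\pi\deg u.
\end{equation}
Modulo $4\pi$, the number $A_u(y)$ is the area enclosed by the curve $u(\cdot,y)$. The next lemma makes this precise. We write $\Omega$ for the area form of $S^2$, so that $u^*\Omega=q(u)\,dx$.

\begin{lemma}[Slicing]\label{slice}
Let $D\subset S^2\setminus\{e_3\}$ be a closed geodesic disc, and let $b$ be a smooth function supported in $D$ with $\int b\,\Omega=4\pi$. Let $\alpha$ be a smooth one-form on $S^2$ which vanishes at $e_3$ and satisfies $d\alpha=(1-b)\Omega$. For $u\in X$ put
$$
B_u(y):=\int_{x_2>y}b(u)q(u)\,dx.
$$
Then $B_u(-\infty)=4\pi\deg u$. For almost every $y$ we have
\begin{equation}\label{stokes}
A_u(y)=\int_\R\alpha_u(\partial_1u)(x_1,y)\,dx_1+B_u(y),
\end{equation}
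and $B_u(y)\in4\pi\Z$ if the curve $u(\cdot,y)$ avoids $D$.
\end{lemma}

Such $b$ and $\alpha$ exist for every $D$. Indeed $(1-b)\Omega$ is exact, and we may subtract an exact form from a primitive to make it vanish at $e_3$.

\begin{proof}
Let $u\in X_c$. The first claim is the degree formula, and \eqref{stokes} is Stokes' theorem. If $u(\cdot,y)$ avoids the connected set $D$, then the restriction of $u$ to $\{x_2>y\}$ has the same degree over all points of $D$, and $B_u(y)$ is $4\pi$ times this degree.

For general $u$, take $u_n\in X_c$ converging to $u$ in $X$. Then $A_{u_n}\to A_u$ and $B_{u_n}\to B_u$ uniformly. Along a subsequence, for almost every $y$, the slices $u_n(\cdot,y)$ converge to $u(\cdot,y)$ in $H^1(\R)$, and hence uniformly. The line integrals converge because $\alpha$ is Lipschitz and vanishes at $e_3$. Finally, the range of $u(\cdot,y)$ together with $e_3$ is compact. If it avoids $D$, then so does $u_n(\cdot,y)$ for large $n$.
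\end{proof}

\begin{lemma}[Momentum bounds]\label{bound}
If $u\in X_0$, then $A_u\in L^1(\R)$. If also $E(u)\le E_*<8\pi$, then
\begin{equation}\label{sharp}
|P(u)|\le\sqrt{N(u)E(u)}+C\|u-e_3\|_4^2,
\end{equation}
and for every measurable $J\subset\R$,
\begin{equation}\label{tail}
\int_J|A_u|\,dy\le C\,E(u)^{1/2}\,\|u-e_3\|_{L^2(\R\times J)}.
\end{equation}
In particular,
\begin{equation}\label{crude}
P(u)^2\le C\,N(u)E(u).
\end{equation}
The constants depend only on $E_*$.
\end{lemma}

\begin{proof}
Given $\eps>0$, choose $g\in C^\infty([-1,1])$ with $g(-1)=0$, with $g(s)=1-s$ near $s=1$, and with $-1\le g'\le\eps$. Define, for $p\in S^2$,
$$
\alpha:=\frac{g(p_3)}{1-p_3^2}\,(p_1\,dp_2-p_2\,dp_1),\qquad b:=1+g'(p_3).
$$
Then $\alpha$ is smooth, $d\alpha=(1-b)\Omega$, and $0\le b\le1+\eps$. Also $b$ is supported in a disc $D=\{p_3\le1-\delta\}$ with $\delta>0$. The coefficient of $\alpha$ equals $1/2$ at $e_3$, so
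\begin{equation}\label{alpha}
|\alpha_p(v)|\le\Big(\frac12|p-e_3|+C_\eps|p-e_3|^2\Big)|v| .
\end{equation}

Write $f:=u-e_3$ and $m(y):=\int|f|^2|\partial_1u|(x_1,y)\,dx_1$. Then
$$
\sup_{x_1}|f(x_1,y)|^3\le3m(y),\qquad \int_\R m\,dy\le\|f\|_4^2\,\|\partial_1u\|_2 .
$$
If $m(y)$ is small enough in terms of $\delta$, the slice avoids $D$, and $B_u(y)\in4\pi\Z$. Since every real number is within $2\pi$ of $4\pi\Z$, we get in all cases
\begin{equation}\label{distB}
\dist(B_u(y),4\pi\Z)\le C_\eps\, m(y)\quad\text{for a.e. }y.
\end{equation}
As $\deg u=0$, the bounded function $B_u$ vanishes at $\pm\infty$. So the left side of \eqref{distB} equals $|B_u(y)|$ for large $|y|$. Hence $B_u$ is integrable, and by \eqref{stokes} and \eqref{alpha} so is $A_u$.

Now let $E(u)\le E_*<8\pi$, and choose $\eps$ with $(1+\eps)E_*<8\pi$. Since $B_u$ vanishes at both ends,
$$
\sup|B_u|\le\tfrac12\Var(B_u)\le\tfrac12(1+\eps)E_*<4\pi .
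$$
Thus $|B_u|\le C\dist(B_u,4\pi\Z)$ everywhere. Combining \eqref{stokes}, \eqref{alpha}, and \eqref{distB} gives
$$
|A_u(y)|\le\frac12\int_\R|f||\partial_1u|(x_1,y)\,dx_1+Cm(y)
$$
for almost every $y$. Integration in $y$ and Cauchy--Schwarz yield \eqref{sharp}. Using $|f|\le2$ in $m$, they also yield \eqref{tail}.
\end{proof}

The next lemma shows that concentration of energy at small scales carries no momentum, as long as the total energy is below $8\pi$.

\begin{lemma}[Weak continuity]\label{weak}
Let $u_n\in X_0$ satisfy $E(u_n)\le E_*<8\pi$, and suppose $\|u_n-U\|_2\to0$. Then $U\in X_0$ and $P(u_n)\to P(U)$.
\end{lemma}

\begin{proof}
Weak compactness gives $U\in X$. It is enough to prove the convergence along a subsequence. By \eqref{var} and Helly's theorem, we may assume that $A_{u_n}$ converges pointwise and boundedly to a function $A$ with $\Var(A)\le E_*$. The tails of $A_{u_n}$ are uniformly small in $L^1$ by \eqref{tail}. Hence $A_{u_n}\to A$ in $L^1$, and $A(\pm\infty)=0$.

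We claim that $A-A_U\in4\pi\Z$ almost everywhere. Fix a countable family of triples $(D,b,\alpha)$ as in Lemma \ref{slice}, such that each non-empty open subset of $S^2$ contains one of the discs. Discard the null set of $y$ for which that lemma fails for one of these triples and one of the maps $U$, $u_n$. Passing to a subsequence and using Fatou's lemma, we have for almost every $y$
$$
\|u_n(\cdot,y)-U(\cdot,y)\|_{L^2(\R)}\to0,\qquad
\liminf_{n\to\infty}\|\partial_1u_n(\cdot,y)\|_{L^2(\R)}<\infty .
$$
Fix such a $y$. Along a further subsequence, depending on $y$, the slices converge uniformly and their derivatives converge weakly in $L^2$. The range of the locally absolutely continuous curve $U(\cdot,y)$, together with $e_3$, is a compact set of area zero. It therefore avoids one of our discs, and so does $u_n(\cdot,y)$ for large $n$ in the subsequence. For the corresponding $\alpha$, Lemma \ref{slice} gives
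$$
A_{u_n}(y)-\int_\R\alpha_{u_n}(\partial_1u_n)\,dx_1\in4\pi\Z,
$$
and likewise for $U$. The line integrals converge, because the coefficients $\alpha_{u_n}$ converge strongly in $L^2(\R)$. This proves the claim.

Thus $A=A_U+4\pi j$ almost everywhere, where $j$ is an integer-valued step function with finitely many jumps, which we take right-continuous. By \eqref{var}, we have $j(+\infty)=0$ and $j(-\infty)=-\deg U$. The derivatives of $A_U$ and $j$ are mutually singular measures, so
\begin{equation}\label{count}
\Var(A_U)+4\pi\Var(j)\le\Var(A)<8\pi .
\end{equation}
If $\deg U\ne0$, each term on the left is at least $4\pi$, which is impossible. So $\deg U=0$, and $j$ vanishes at both ends. If $j\not\equiv0$ then $\Var(j)\ge2$, which again contradicts \eqref{count}. Hence $A=A_U$ almost everywhere, and $P(u_n)\to P(U)$.
\end{proof}

\subsection{First variation and conservation laws}

A smooth family $u=u_\sigma$ of $S^2$-valued maps satisfies
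$$
\partial_\sigma q(u)=\partial_1\big(u\cdot(\partial_\sigma u\times\partial_2u)\big)-\partial_2\big(u\cdot(\partial_\sigma u\times\partial_1u)\big),
$$
because the triple product of three tangent vectors vanishes. Suppose that the family has degree zero and is $C^1$ with values in $e_3+H^\infty$. Integrating over $\{x_2>y\}$ and then in $y$, we find
\begin{equation}\label{dP}
P(u_{\sigma_1})-P(u_{\sigma_0})=\int_{\sigma_0}^{\sigma_1}\int_{\R^2}\partial_\sigma u\cdot(\partial_1u\times u)\,dx\,d\sigma .
\end{equation}
For a solution of \eqref{sm}, with $\sigma=t$, the inner integral is $-\int\Delta u\cdot\partial_1u\,dx=0$. So $P$ is conserved. The mass is conserved because $\partial_tu_3=\operatorname{div}(u_1\nabla u_2-u_2\nabla u_1)$.

Formula \eqref{dP} also holds for $u_\sigma=\Pi(U+\phi_0+\sigma\phi_1)$, where $U\in X_0$ has energy below $8\pi$ and $\phi_0+\sigma\phi_1$ is a sufficiently small test function. To see this, approximate $U$ by elements of $X_c$, and use Lemma \ref{weak} on the left side.

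\begin{proof}[Proof of Proposition \ref{obs}]
Write $f(t):=u(t)-e_3$. The conserved quantity $|P|-\sqrt{NE}$ is positive. By \eqref{sharp}, there is $c_0>0$ with $\|f(t)\|_4\ge c_0$ for all $t$. On a square $\Box$ of side $L$ we have the Gagliardo--Nirenberg inequality
\begin{equation}\label{gn}
\|f\|_{L^4(\Box)}^4\le C\|f\|_{L^2(\Box)}^2\Big(\|\nabla f\|_{L^2(\Box)}^2+L^{-2}\|f\|_{L^2(\Box)}^2\Big).
\end{equation}
Let $\eta(t):=\sup_{x_0}\int_{|x-x_0|\le1}|\nabla u(t)|^2\,dx$. Summing \eqref{gn} over a tiling of the plane gives, for $L\ge1$,
$$
c_0^4\le C\,N(u)\big(L^2\eta(t)+L^{-2}N(u)\big).
$$
Choosing $L$ large, we conclude that $\inf_t\eta(t)>0$.
\end{proof}

\section{Concentration-compactness}\label{cc-sec}

We need a way to remove a profile from a sequence of maps, and a reason why splitting costs energy. Subtraction does not preserve the sphere, so we remove the profile by cutting along a circle.

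\begin{lemma}[Removing a profile]\label{split}
Let $u_n\in X_0$ satisfy $E(u_n)\le E_*<8\pi$, and suppose that $u_n-e_3\rightharpoonup U-e_3$ weakly in $H^1$. Then $U\in X_0$, and for large $n$ there are $w_n\in X_0$ with
\begin{align*}
N(u_n)&=N(U)+N(w_n)+o(1),\\
P(u_n)&=P(U)+P(w_n)+o(1),\\
E(u_n)&\ge E(U)+E(w_n)+o(1).
\end{align*}
\end{lemma}

\begin{proof}
By Rellich's theorem we can choose $L_n\to\infty$ so slowly that $\|u_n-U\|_{L^2(|x|\le2L_n)}\to0$. By Fubini's theorem there is $r_n\in[L_n,2L_n]$ such that the trace of $u_n-e_3$ on the circle $|x|=r_n$ has $H^1$ norm $O(L_n^{-1/2})$. In particular, this trace tends to zero uniformly. Define
$$
h_n(x):=\Pi\Big(e_3+\big(1-\big||x|-r_n\big|\big)_+\big(u_n(r_nx/|x|)-e_3\big)\Big).
$$
Then $h_n-e_3\to0$ in $H^1\cap L^\infty$, and $h_n$ agrees with $u_n$ on the circle. By \eqref{bog} and \eqref{crude}, we have $\deg h_n=0$ for large $n$, and $P(h_n)\to0$.

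Define $v_n,w_n\in X$ by
$$
(v_n,w_n):=\begin{cases}(u_n,h_n)&\text{if }|x|<r_n,\\ (h_n,u_n)&\text{if }|x|\ge r_n.\end{cases}
$$
Almost everywhere we have
\begin{equation}\label{add}
q(v_n)+q(w_n)=q(u_n)+q(h_n),
\end{equation}
and the same identity holds for the densities of $E$ and $N$. Thus $\deg v_n=-\deg w_n$ and $E(v_n)+E(w_n)\le E_*+o(1)$. By \eqref{bog}, both degrees vanish for large $n$. Now \eqref{add} gives $P(v_n)+P(w_n)=P(u_n)+o(1)$.

Finally, $\|v_n-U\|_2\to0$. So $N(v_n)\to N(U)$ and $\liminf E(v_n)\ge E(U)$, while Lemma \ref{weak} gives $U\in X_0$ and $P(v_n)\to P(U)$.
\end{proof}

The cost of splitting comes from stretching in the direction transverse to the momentum. For $s>0$ put $u^{[s]}(x):=u(x_1,x_2/s)$. This multiplies both $N$ and $P$ by $s$, and so
\begin{equation}\label{stretch}
K(u^{[s]})=sK(u),\qquad E(u^{[s]})=sE_1(u)+s^{-1}E_2(u).
\end{equation}

\begin{proof}[Proof of Lemma \ref{efn}]
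We begin with (a). Let $\kappa>M(Q)$. The Pohozaev identities give $\|\nabla Q\|_2^2=\frac12\|Q\|_4^4$. By approximating $(\kappa/M(Q))^{1/2}Q$, we therefore find a real $\psi\in C_c^\infty(\R^2)$ with
\begin{equation}\label{neg}
\int\psi^2=\kappa,\qquad \int|\nabla\psi|^2<\frac12\int\psi^4 .
\end{equation}
For large $k$, define
$$
\theta:=2\arcsin\frac{\psi}{\sqrt2\,k},\qquad
u:=(\sin\theta\cos kx_1,\ \sin\theta\sin kx_1,\ \cos\theta)\in X_c .
$$
Then $1-\cos\theta=\psi^2/k^2$ and $q(u)=-k\,\partial_2(1-\cos\theta)$. It follows that $\deg u=0$, $N(u)=\kappa/k^2$, and $P(u)=\kappa/k$. Thus $K(u)=\kappa$. On the other hand,
\begin{align*}
E(u)&=\frac12\int\big(|\nabla\theta|^2+k^2\sin^2\theta\big)\,dx\\
&=\kappa+\frac1{k^2}\int\Big(\frac{|\nabla\psi|^2}{1-\psi^2/(2k^2)}-\frac12\psi^4\Big)\,dx .
\end{align*}
By \eqref{neg}, this is less than $\kappa$ when $k$ is large. This proves (a).

The function $\EE$ is non-decreasing by definition, and is therefore finite by (a). By \eqref{stretch},
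\begin{equation}\label{sub}
\EE(\kappa)\le\EE(s\kappa)\le s\,\EE(\kappa)\qquad\text{for }s\ge1,
\end{equation}
which implies continuity. For each $E_*<8\pi$, estimate \eqref{crude} bounds $K$ on maps of energy at most $E_*$. This gives (b).

Suppose that (c) fails, and put $s:=\kappa/\kappa'>1$. By \eqref{sub} we have $\EE(\kappa)=s\,\EE(\kappa')$, so $\kappa'$ is admissible. Let $u_n$ be a minimizing sequence for $\kappa'$ with $N(u_n)=1$. By \eqref{sharp},
$$
C\liminf_{n\to\infty}\|u_n-e_3\|_4^2\ge\sqrt{\kappa'}-\sqrt{\EE(\kappa')}>0 .
$$
Ladyzhenskaya's inequality $\|f\|_4^4\le C\|f\|_2^2\|\partial_1f\|_2\|\partial_2f\|_2$ then shows that $E_2(u_n)\ge c_1>0$ for large $n$. By \eqref{stretch},
$$
\EE(\kappa)\le\liminf_{n\to\infty}E(u_n^{[s]})\le s\,\EE(\kappa')-(s-s^{-1})c_1<\EE(\kappa),
$$
a contradiction.
\end{proof}

\section{The Euler--Lagrange equation}\label{el-sec}

In this section we prove Proposition \ref{el}. The equation for a minimizer is critical for elliptic regularity, and we use the following result of Sharp and Topping, stated for the exponent $3/2$. Here $B_r\subset\R^2$ is the disc of radius $r$ about the origin.

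\begin{theorem}[Elliptic regularity, \cite{sharptop}]\label{reg}
Let $f\in H^1(B_1;\R^3)$ be a weak solution of $-\Delta f=\Theta\cdot\nabla f+F$, where $\Theta\in L^2(B_1;so(3)\otimes\R^2)$ and $F\in L^{3/2}(B_1)$. Then $f\in W^{2,3/2}_{\mathrm{loc}}(B_1)$. If $\|\Theta\|_{L^2(B_1)}$ is less than a certain absolute constant, then
$$
\|f\|_{W^{2,3/2}(B_{1/2})}\le C\big(\|F\|_{L^{3/2}(B_1)}+\|f\|_{L^1(B_1)}\big).
$$
\end{theorem}

\begin{proof}[Proof of Proposition \ref{el}]
Dilating and reflecting, we may assume that $N(U)=1$ and $p:=P(U)\ge\sqrt\kappa$.

\emph{Step 1: the equation.} For small $(\sigma,\phi)\in\R\times C_c^\infty(\R^2;\R^3)$, consider the competitor $(\Pi(U+\phi))^{[e^\sigma]}\in X_0$. By \eqref{dP} and \eqref{stretch}, its values of $E$ and $K$ are $C^1$ functions near the origin of any finite-dimensional space of parameters. Their differentials at the origin are
\begin{align*}
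dE(\sigma,\phi)&=\sigma\big(E_1(U)-E_2(U)\big)+\int\big(\nabla U\cdot\nabla\phi-|\nabla U|^2U\cdot\phi\big)\,dx,\\
dK(\sigma,\phi)&=\sigma p^2+\int\big(2p\,\partial_1U\times U+p^2(e_3-U_3U)\big)\cdot\phi\,dx .
\end{align*}
The functional $dK$ is non-zero, and minimality gives $dE\ge0$ wherever $dK>0$. Hence $dE=\mu\,dK$ for some $\mu\ge0$. If $K(U)>\kappa$, all small variations satisfy the constraint, and so $\mu=0$.

Taking $\phi=0$ gives $\mu p^2\le E(U)<\kappa\le p^2$, so $\mu<1$. Taking $\sigma=0$ gives
\begin{equation}\label{ell}
-\Delta U=|\nabla U|^2U+c\,\partial_1U\times U+\omega(e_3-U_3U)
\end{equation}
in the sense of distributions, where $c:=2\mu p$ and $\omega:=\mu p^2$.

\emph{Step 2: regularity.} Put $f:=U-e_3$ and $\Theta_{ij}:=U_i\nabla U_j-U_j\nabla U_i$. Since $|U|=1$, equation \eqref{ell} reads $-\Delta f=\Theta\cdot\nabla f+F$, with $\Theta\in L^2(\R^2)$ and $|F|\le C(|\nabla f|+|f|)$. Theorem \ref{reg} and Sobolev embedding give $f\in W^{1,6}_{\mathrm{loc}}$, and
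$$
\|f\|_{W^{1,6}(x_0+B_{1/2})}\le C\|f\|_{H^1(x_0+B_1)}
$$
for all sufficiently large $|x_0|$. Summing over a covering, we get $f\in W^{1,6}(\R^2)$.

The right side of \eqref{ell} is now in $L^2\cap L^3$. So $f\in H^2\cap W^{2,3}$, and $\nabla f$ is bounded. If $f\in H^k\cap W^{1,\infty}$ with $k\ge2$, the product estimate in $H^{k-1}\cap L^\infty$ puts the right side of \eqref{ell} in $H^{k-1}$. By induction, $f\in H^\infty$.

If $\mu=0$, then $U$ is a smooth harmonic map of finite energy, so $E(U)=4\pi|\deg U|=0$. This contradicts $N(U)=1$. Hence $0<\mu<1$. It follows that $K(U)=\kappa$, that $c>0$, and that
$$
\omega-c^2/4=\mu(1-\mu)\kappa>0 .
$$
Taking the cross product of \eqref{ell} with $U$ gives
$$
U\times\Delta U=-c\,\partial_1U+\omega\,e_3\times U,
$$
which says that \eqref{wave} solves \eqref{sm}.

\emph{Step 3: decay.} By \eqref{ell}, the function $w:=U_1+iU_2$ satisfies
$$
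\Delta w=icU_3\,\partial_1w+\big(\omega U_3-|\nabla U|^2-ic\,\partial_1U_3\big)w .
$$
Consequently
\begin{align*}
\tfrac12\Delta|w|^2&\ge|\nabla w|^2-c|w||\nabla w|+\big(\omega U_3-|\nabla U|^2\big)|w|^2\\
&\ge\big(\omega U_3-|\nabla U|^2-c^2/4\big)|w|^2 .
\end{align*}
At infinity, $U\to e_3$ and $\nabla U\to0$. So for some $a>0$ we have $\Delta|w|^2\ge a^2|w|^2$ outside a large disc. The maximum principle gives $|w|^2\le Ce^{-a|x|}$. Since $1-U_3\le|w|^2$ wherever $U_3\ge0$, the whole of $f$ decays exponentially. Its derivatives are all bounded, so by interpolation they decay exponentially too.
\end{proof}

\section{Proof of Proposition \ref{ps}}\label{ps-sec}

Discarding finitely many terms, we may assume that $E(u_n)\le E_*<8\pi$. Since $\kappa$ is admissible, \eqref{sharp} shows that $\liminf\|u_n-e_3\|_4>0$. Summing \eqref{gn} over unit squares gives
$$
\|u_n-e_3\|_4^4\le C\,\|u_n-e_3\|_{H^1}^2\ \sup_{\Box}\|u_n-e_3\|_{L^2(\Box)}^2 .
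$$
After translating and passing to a subsequence, we thus have $u_n-e_3\rightharpoonup U-e_3\ne0$ weakly in $H^1$. In particular, $N(U)>0$ and $E(U)>0$.

Apply Lemma \ref{split}, and pass to a subsequence along which $N(w_n)$, $P(w_n)$, and $E(w_n)$ have limits $N'$, $P'$, and $E'$. Then
\begin{equation}\label{dec}
N(U)+N'=1,\qquad P(U)+P'\ge\sqrt\kappa,\qquad E(U)+E'\le\EE(\kappa),
\end{equation}
and by \eqref{crude},
\begin{equation}\label{rem}
(P')^2\le CN'E'.
\end{equation}
Put $\kappa_1:=K(U)$ and $\kappa_2:=(P')^2/N'$. If $N'=0$, then $P'=0$ and we put $\kappa_2:=0$. By the definition and continuity of $\EE$,
$$
E(U)\ge\EE(\kappa_1),\qquad E'\ge\EE(\kappa_2).
$$
By \eqref{dec} and Cauchy--Schwarz,
$$
\sqrt\kappa\le\sqrt{\kappa_1N(U)}+\sqrt{\kappa_2N'}\le\sqrt{\kappa_1+\kappa_2}.
$$

Since $E(U)>0$, we have $\EE(\kappa_2)<\EE(\kappa)$. Thus $\kappa_2<\kappa$, and so $\kappa_1>0$. If $\kappa_1<\kappa$, then Lemma \ref{efn}(c) gives
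$$
\EE(\kappa)\ge\EE(\kappa_1)+\EE(\kappa_2)>\frac{\kappa_1+\kappa_2}{\kappa}\,\EE(\kappa)\ge\EE(\kappa),
$$
which is absurd. Therefore $\kappa_1\ge\kappa$. By \eqref{dec}, the map $U$ is a minimizer for $\kappa$, and $E'=0$.

It remains to exclude a loss of mass. By \eqref{rem} we have $P'=0$, so $P(U)\ge\sqrt\kappa$. Proposition \ref{el} gives $P(U)^2=\kappa N(U)\le\kappa$. Hence $N(U)=1$ and $P(U)=\sqrt\kappa$. Both the mass and the energy of $u_n$ now converge to those of $U$, so the weak convergence in $H^1$ is strong. This proves Proposition \ref{ps}, and with it Theorem \ref{main}.

\section{Small-amplitude analogues}

At the lower end of the energy range, solitary waves can also be constructed by perturbation. This gives neither stability nor the full range of energies, but it uses only a small piece of the target.

Let $\Sigma$ be a Riemann surface with a conformal metric. Suppose that near a point $o$ the metric has the form $\rho(|z|^2)|dz|^2$, where $z$ is a holomorphic coordinate centered at $o$, and $\rho$ is smooth with $\rho(0)=1$. Put $h:=-\rho'/\rho$. The Gauss curvature at $o$ is $\mathcal K=2h(0)$. In this chart the Schr\"odinger map equation is
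\begin{equation}\label{chart}
iz_t+\Delta z=h(|z|^2)\,\bar z\,\big((\partial_1z)^2+(\partial_2z)^2\big),
\end{equation}
and the energy is $\frac12\int\rho(|z|^2)|\nabla z|^2\,dx$. The unit sphere corresponds to $\rho(s)=(1+s/4)^{-2}$.

\begin{theorem}[Solitary waves of small amplitude]\label{small}
Suppose that $\mathcal K>0$. For all small $\eps>0$ there is a non-zero $W_\eps\in H^\infty(\R^2;\C)$ such that
\begin{equation}\label{ansatz}
z_\eps(t,x):=\eps\,e^{i(x_1-(1-\eps^2)t)}\,W_\eps\big(\eps(x_1-2t),\eps x_2\big)
\end{equation}
solves \eqref{chart}. As $\eps\to0$, we have $\|z_\eps\|_{L^\infty_{t,x}}=O(\eps)$, and the energy of $z_\eps$ tends to $M(Q)/\mathcal K$.
\end{theorem}

\begin{proof}
Substituting \eqref{ansatz} into \eqref{chart} gives $\Phi(\eps,W)=0$, where
$$
\Phi(\eps,W):=W-(1-\Delta)^{-1}\Big[h(\eps^2|W|^2)\,\overline W\Big(W^2-2i\eps W\partial_1W-\eps^2\sum_{j=1}^2(\partial_jW)^2\Big)\Big].
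$$
Let $Y$ be the real Banach space of those $W\in H^3(\R^2;\C)$ which are even in $x_2$ and satisfy $W(-x_1,x_2)=\overline{W(x_1,x_2)}$. Put $W_0:=(2/\mathcal K)^{1/2}Q$. The expression in square brackets inherits both symmetries, and $H^2$ is an algebra. So $\Phi$ is a $C^1$ map from a neighborhood of $(0,W_0)$ in $\R\times Y$ to $Y$, and $\Phi(0,W_0)=0$.

The derivative of $\Phi$ in $W$ at this point is a compact perturbation of the identity. An element $a+ib$ of its kernel, with $a$ and $b$ real, obeys
$$
(1-\Delta-3Q^2)a=0,\qquad(1-\Delta-Q^2)b=0 .
$$
The $L^2$ kernels of these two operators are spanned by $\partial_1Q,\partial_2Q$ and by $Q$ respectively \cite{weinstein2}, \cite{kwong}. But $a$ is even in both variables, and $b$ is odd in $x_1$. Hence $a=b=0$, and the derivative is invertible.

The implicit function theorem now provides solutions $W_\eps\to W_0$ in $Y$. The equation shows that $W_\eps\in H^k$ implies $W_\eps\in H^{k+1}$ for $k\ge3$, so $W_\eps\in H^\infty$. The energy of $z_\eps$ is
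$$
\frac12\int\rho(\eps^2|W_\eps|^2)\big(|iW_\eps+\eps\partial_1W_\eps|^2+\eps^2|\partial_2W_\eps|^2\big)\,dx,
$$
which tends to $\frac12\|W_0\|_2^2=M(Q)/\mathcal K$.
\end{proof}

\begin{remark}
The energy density of $z_\eps$ is translated rigidly, so $z_\eps$ does not disperse. One may take $\Sigma$ to be a torus whose metric contains a small spherical cap. Every harmonic map from $S^2$ to such a torus is holomorphic or antiholomorphic, and hence constant. So scattering can fail for a compact target with no non-constant harmonic spheres.
\end{remark}

\begin{remark}
For wave maps, Sterbenz and Tataru \cite{st1} derive spacetime bounds from bounded energy together with sufficient smallness of the Littlewood--Paley pieces in $L^\infty_{t,x}$. This is the analytic basis of their threshold theorem \cite{st2}. Theorem \ref{small} shows that the corresponding statement for Schr\"odinger maps into $S^2$ is false, even at energies below $4\pi$.
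\end{remark}

\end{document}
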